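# Spinor cohomology and pseudo-hyperbolic geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a closed $p$-manifold have an equivariant spacelike immersion into $\mathbb R^{p,q}$ with linear monodromy. We prove that its cohomology with coefficients in the flat spinor bundle vanishes outside the middle degree, with a spectral gap that is uniform over finite covers and unitary twists. This extends the spinor case of the Raghunathan and Borel–Wallach vanishing theorems from hyperbolic lattices to entire higher-dimensional Teichmüller spaces. We deduce that these spaces are rigid inside exceptional Lie groups. We also obtain exponential torsion growth for thin integral local systems on non-arithmetic hyperbolic 3-manifolds.

## 1. Introduction

Many rigidity properties of a lattice $\Gamma$ in a Lie group come from the vanishing of a twisted cohomology group. For cocompact lattices, the standard tool is the Bochner formula of Matsushima and Murakami [MM], whose curvature term was analyzed by Raghunathan [Ra] and by Borel and Wallach [BW]. If $\Gamma\subset\mathbf{Spin}(p,1)$ and $S$ is the spin representation, their results give
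$$H^k(\Gamma,S)=0\qquad\text{for }2k\neq p.\tag{1.1}$$
They also give a lower bound for the Laplacian that persists in all finite covers. When such a bound holds in every degree, the local system is called *strongly acyclic*. Bergeron and Venkatesh [BV] used strongly acyclic integral local systems to prove exponential growth of torsion in the homology of arithmetic hyperbolic 3-manifolds.

Hyperbolic lattices belong to a larger and more flexible class. Let $\mathbb H^{p,q-1}$ be the space of negative lines in $\mathbb R^{p,q}$. Danciger, Guéritaud, and Kassel [DGK1] introduced $\mathbb H^{p,q-1}$-convex cocompact representations $\Gamma\to\mathbf{PO}(p,q)$. If $\Gamma$ is word hyperbolic with boundary $S^{p-1}$, these representations form a union of connected components of the representation variety. This theorem of Beyrer and Kassel [BK] extends work of Barbot [Bar] on anti-de Sitter geometry. Such components can contain Zariski dense representations. They also occur for groups that are not hyperbolic lattices [LM], [MST].

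We ask whether (1.1) holds throughout these components. Near a lattice in $\mathbf{Spin}(p,1)$ it follows from semicontinuity. Far from a lattice, the quotient manifold is not locally symmetric, and the Bochner formula contains second fundamental form terms with no evident sign. Bismut, Ma, and Zhang [BMZ] obtain spectral gaps on general manifolds, but their result is asymptotic in the highest weight and requires a non-degeneracy condition. We know of no earlier result that covers the spin representation.

Our approach replaces the Bochner formula by a Lefschetz operator. By a theorem of Seppi, Smith, and Toulisse [SST], the group acts cocompactly on a $p$-dimensional spacelike submanifold. Let $u$ be its position vector and let $\gamma$ denote Clifford multiplication. On spinor-valued forms, consider
$$L=\gamma(du)\wedge .$$
This operator raises degree by one and satisfies pointwise Hodge–Riemann relations. In signature $(3,3)$, the form $du$ is the fiberwise hyperkähler triple of semi-flat $G_2$ geometry [Ba], [Don]. Since the monodromy is linear, $\gamma(u)$ is globally defined and makes $L$ null-homotopic.

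The use of a null-homotopic Lefschetz operator to prove vanishing is Gromov's idea [Gr]. Koszul's vanishing theorem for convex affine manifolds [Ko] is a close relative. Our operator is not parallel, so we have no Kähler identities. As in the work of Dinh and Nguyên on mixed Hodge–Riemann relations [DN], we instead solve a differential equation to find primitive representatives.

Torsion growth requires integral monodromy as well. A lattice in $\mathbf{SL}_2(\mathbb C)$ that preserves a $\mathbb Z$-structure in a non-trivial representation of $\mathbf{SL}_2(\mathbb C)$ is arithmetic. Thus the local systems of [BV] are unavailable on non-arithmetic manifolds. Allowing $q$ to be large provides integral spacelike representations for every compact right-angled polyhedron in $\mathbb H^3$. The results are as follows.

**Theorem.**

1. *Let $\Gamma$ be a torsion-free word hyperbolic group with boundary $S^{p-1}$, and let $\rho\colon\Gamma\to\mathbf{Spin}_0(p,q)$ be $\mathbb H^{p,q-1}$-convex cocompact. Then $H^k(\Gamma,S\otimes U)=0$ for $2k\ne p$ and every finite-dimensional unitary representation $U$.*
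2. *The reflection group of every compact right-angled polyhedron in $\mathbb H^3$ has a torsion-free subgroup $\Gamma$ of finite index with a faithful, strongly acyclic representation on a lattice $\Lambda\cong\mathbb Z^r$, whose Zariski closure is a spin group. Along every chain of finite index normal subgroups $\Gamma_i$ with trivial intersection,*
$$\lim_{i\to\infty}\frac{\log|H_1(\Gamma_i,\Lambda)|}{[\Gamma:\Gamma_i]}$$
*exists and is positive.*

Part 2 includes the Löbell polyhedra, all but three of which are non-arithmetic [BD]. It concerns twisted coefficients, and we do not prove the torsion growth conjecture for trivial coefficients. Part 1 also shows that, for $p\geq3$, the components of [BK] give connected components of representation varieties of type $F_4$, $E_6$, $E_7$, and $E_8$ (Theorem 3).

## 2. Spacelike manifolds, spinors, and Hodge–Riemann relations

### 2.1. Spacelike representations

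Let $p\geq2$ and $q\geq1$. The form $\langle\,,\rangle$ on $\mathbb R^{p,q}$ has $p$ positive directions, and $\mathbf{Spin}_0(p,q)$ is the identity component of its spin group.

**Definition 1.** Let $M$ be a closed connected $p$-manifold. A representation $\rho\colon\pi_1(M)\to\mathbf{Spin}_0(p,q)$ is *spacelike* if there is a smooth $\rho$-equivariant map $u\colon\tilde M\to\mathbb R^{p,q}$ for which $g=\langle du,du\rangle$ is positive definite.

We regard $u$ as a section of the associated flat bundle and give $M$ the metric $g$. The space of positive $p$-planes is contractible. An orientation of one such plane therefore orients all of them, invariantly under $\mathbf{Spin}_0(p,q)$. This orients $M$.

The following lemma allows us to use piecewise linear maps.

**Lemma 1.** *Let $M$ be a closed connected topological $p$-manifold, and let $u\colon\tilde M\to\mathbb R^{p,q}$ be continuous and $\rho$-equivariant. Suppose every point has a neighborhood on which $u$ is injective and*
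$$\langle u(a)-u(b),u(a)-u(b)\rangle\geq c\,|u(a)-u(b)|^2\tag{2.1}$$
*for some $c>0$, where $|\cdot|$ is a Euclidean norm. Then $\rho$ is spacelike for some smooth structure on $M$.*

*Proof.* Write $u=(x,y)\in\mathbb R^p\oplus\mathbb R^q$. By invariance of domain, the hypothesis says that $x$ is a local homeomorphism and that $y$ is locally a function of $x$ with Lipschitz constant less than one.

Call a point *good* if this function is smooth near it. Equivalently, $u$ maps a neighborhood of the point onto a smooth spacelike submanifold. The good points form an invariant set.

Cover $M$ by finitely many compact sets $K_j$, each contained in an evenly covered open set $B_j$. Lift $B_j$ to $\tilde M$ and give it the Euclidean structure pulled back by $x$. Choose a smooth cutoff $\chi\colon B_j\to[0,1]$ with compact support that equals one near $K_j$. Replace $y$ on this lift by
$$y+\chi\,(y_\varepsilon-y),$$
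where $y_\varepsilon$ is a mollification of $y$, and extend the change equivariantly.

Near the support of $\chi$, the local Lipschitz constants of $y$ have a common bound $\kappa<1$. The new constants are at most $\kappa+\|d\chi\|_\infty\|y_\varepsilon-y\|_\infty$, which is less than one for small $\varepsilon$. Thus the hypothesis is preserved. Good points remain good, and all points over $K_j$ become good.

After finitely many steps every point is good. The local images of $u$ then define the required smooth structure. ∎

### 2.2. Flat spinor bundles

Let $S$ be a *Clifford module*, that is, a finite-dimensional complex vector space with a linear map $\gamma\colon\mathbb R^{p,q}\to\operatorname{End}(S)$ satisfying $\gamma(v)^2=\langle v,v\rangle$. The spin group acts on $S$, and $a\gamma(v)a^{-1}=\gamma(av)$ for $a\in\mathbf{Spin}_0(p,q)$. Every spin or half-spin representation is a summand of a Clifford module.

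Fix an orthonormal basis $e_1,\dots,e_{p+q}$ whose first $p$ vectors are positive and positively oriented. Put $\gamma_j=\gamma(e_j)$. By averaging, choose a Hermitian metric $(\,,)_0$ for which all the $\gamma_j$ are unitary. Then $\gamma_j$ is self-adjoint for $j\leq p$ and skew-adjoint for $j>p$. Define a non-degenerate sesquilinear form by
$$h(s,t)=(\omega_0^{-1}s,t)_0,\qquad\omega_0=\gamma_1\cdots\gamma_p .$$
Moving $\gamma_j$ past $\omega_0$ produces the sign $(-1)^{p-1}$ for $j\le p$ and the sign $(-1)^p$ for $j>p$. Consequently
$$h(\gamma(v)s,t)=(-1)^{p-1}h(s,\gamma(v)t)\qquad\text{for all }v\in\mathbb R^{p,q}.\tag{2.2}$$
It follows that $\gamma_j\gamma_l$ is skew for $h$ when $j\neq l$. These elements span the spin Lie algebra, so $h$ is invariant under $\mathbf{Spin}_0(p,q)$.

Now let $\rho$ be spacelike, and let $U$ be a finite-dimensional unitary representation of $\pi_1(M)$. Denote by $\mathcal S$ the flat bundle with fiber $S\otimes U$. It inherits Clifford multiplication and a parallel form, still denoted by $\gamma$ and $h$.

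At a point of $M$, let $v_1,\dots,v_p$ be the image under $du$ of an oriented orthonormal frame. Set
$$\omega=\gamma(v_1)\cdots\gamma(v_p),\qquad (s,t)=h(\omega s,t).\tag{2.3}$$
The element $\omega$ does not depend on the frame. Some element of $\mathbf{Spin}_0(p,q)$ carries $e_1,\dots,e_p$ to $v_1,\dots,v_p$. Hence (2.3) is a positive definite Hermitian metric on $\mathcal S$. For this metric, Clifford multiplication by a unit tangent vector or a unit normal vector is unitary.

We use this metric and $g$ to define all norms, the adjoint $d^*$, and the Laplacian $\Delta=dd^*+d^*d$ on $\Omega^k=\Omega^k(M,\mathcal S)$. Put
$$R=\max_M\|\gamma(u)\|_{\mathrm{op}} .$$
If $\langle u,u\rangle=-1$, then $u$ is a unit normal vector and $R=1$.

For real forms $a,b$, write $h\big((a\otimes s)\wedge(b\otimes t)\big)=h(s,t)\,a\wedge b$. Define $\star\colon\Omega^{p-k}\to\Omega^k$ by
$$h(\eta\wedge\zeta)=(\star\eta,\zeta)\operatorname{vol}.$$
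Since $\omega$ is unitary, $\star$ is an isometry. Stokes' theorem gives $d^*\star=\pm\star d$, and therefore
$$\Delta\star=\star\Delta.\tag{2.4}$$

### 2.3. The Lefschetz operator

Define $L\alpha=\gamma(du)\wedge\alpha$. Since $\gamma$ is parallel,
$$L\alpha=d(\gamma(u)\alpha)-\gamma(u)\,d\alpha,\qquad dL=-Ld.\tag{2.5}$$
For $2k\leq p$, put $m=p-2k$. A $k$-form $\alpha$ is *primitive* if $L^{m+1}\alpha=0$.

**Lemma 2.** *Let $2k\le p$. There is a Hermitian quadratic form $Q$ on $\Lambda^kT^*M\otimes\mathcal S$ such that*
$$h(L^m\alpha\wedge\alpha)=\pm\, m!\,Q(\alpha)\operatorname{vol},$$
*with a sign depending only on $p$ and $k$. If $\alpha$ is primitive, then $Q(\alpha)=|\alpha|^2$. Moreover, there are positive constants $C_1,C_2$, depending only on $p$, such that every $\alpha$ satisfies*
$$|\alpha|^2\leq C_1Q(\alpha)+C_2|L^{m+1}\alpha|^2.\tag{2.6}$$

*Proof.* Work at one point. Let $\theta_j$ be the coframe corresponding to the vectors $v_j$ in (2.3), and put $x_j=\theta_j\wedge\otimes\,\gamma(v_j)$. For distinct indices, both the exterior factors and the Clifford factors anticommute. Thus
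$$x_jx_l=x_lx_j,\qquad x_j^2=0,\qquad L=x_1+\dots+x_p.$$
For $I\subset\{1,\dots,p\}$, write $x_I=\prod_{j\in I}x_j$. Every $k$-form has a unique expression $\alpha=\sum_{|I|=k}x_Is_I$, and $|\alpha|^2=\sum|s_I|^2$.

By (2.2),
$$h(x_j\eta\wedge\zeta)=(-1)^{p-1+\deg\eta}\,h(\eta\wedge x_j\zeta).\tag{2.7}$$
Let $|J|=k$ and $|K|=p-k$. Then $h(x_Ks\wedge x_Jt)$ vanishes unless $K=J^c$. In that case, (2.7) and (2.3) show that it equals $\pm(s,t)\operatorname{vol}$, with a sign depending only on $p$ and $k$. Since
$$L^mx_I=m!\sum_{K\supset I,\ |K|=p-k}x_K,$$
the first assertion holds with
$$Q(\alpha)=(-1)^k\sum_{I\cap J=\emptyset}(s_I,s_J).$$

Suppose that $\alpha$ is primitive, and put $\sigma_T=\sum_{I\cap T=\emptyset}s_I$. If $|T|<k$, then $L^{p-k-|T|}\alpha=0$. The coefficient of $x_{T^c}$ in this form is a non-zero multiple of $\sigma_T$, so $\sigma_T=0$. For $|J|=k$, inclusion–exclusion now gives
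$$s_J=\sum_{T\subset J}(-1)^{|T|}\sigma_T=(-1)^k\sigma_J .$$
Hence $Q(\alpha)=\sum_J|s_J|^2$.

In the coordinates $s_I$, the form $Q$ and the map $L^{m+1}$ are given by real matrices $B$ and $A$, tensored with the identity of the fiber. These matrices depend only on $p$ and $k$. We have shown that $B$ is positive definite on $\ker A$. Thus $B+tA^{\mathsf T}A$ is positive definite for large $t$, which proves (2.6). ∎

We can now state the vanishing theorem in its general form. It requires neither word hyperbolicity nor a curvature condition on $u$.

**Theorem 1.** *Let $\rho$ be a spacelike representation of a closed $p$-manifold $M$, and let $\mathcal S$ be as above.*

1. *For $2k\neq p$, we have $H^k(M,\mathcal S)=0$. The Laplacian on $\Omega^k$ satisfies $\Delta\geq c_pR^{-2}$, where $c_p>0$ depends only on $p$.*
2. *For $2k=p$, the intersection form $\int_Mh(\alpha\wedge\beta)$ on $H^k(M,\mathcal S)$ is definite. This space has dimension $|\chi(M)|\operatorname{rank}\mathcal S$.*

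The number $R$ does not change in finite covers. In particular, $\mathcal S$ is strongly acyclic when $p$ is odd.

## 3. The de Rham complex

We first solve the equation that produces primitive representatives.

**Lemma 3.** *Let $1\leq k\leq p/2$ and $m=p-2k$. Every exact form $\eta\in\Omega^{p-k+1}$ equals $L^{m+1}d\beta$ for some $\beta\in\Omega^{k-1}$.*

*Proof.* Put $T=L^{m+1}d$ on $\Omega^{k-1}$, and let $D=\star T\colon\Omega^{k-1}\to\Omega^{k-1}$. By (2.5), (2.7), and Stokes' theorem,
$$(D\beta,\zeta)_{L^2}=\int_Mh(T\beta\wedge\zeta)=\pm\int_Mh(\beta\wedge T\zeta).$$
Since $h$ is non-degenerate, $D^*$ is the composition of $T$ with a bundle isomorphism. Consider the formally self-adjoint operator
$$\square=DD^*+dd^*\qquad\text{on }\Omega^{k-1}.$$

*The operator $\square$ is elliptic.* Suppose that its symbol at a real covector $\xi\neq0$ annihilates $\zeta$. Then $L^{m+1}(\xi\wedge\zeta)=0$ and $\iota_\xi\zeta=0$. Thus $\xi\wedge\zeta$ is primitive. We also have
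$$h\big(L^m(\xi\wedge\zeta)\wedge(\xi\wedge\zeta)\big)=0,$$
because $\xi$ occurs twice. Lemma 2 gives $\xi\wedge\zeta=0$. Together with $\iota_\xi\zeta=0$, this forces $\zeta=0$.

*The kernel of $\square$ consists of closed forms.* If $\square\zeta=0$, then $T\zeta=0$, so $d\zeta$ is primitive. Since $L^md\zeta$ is closed, Lemma 2 and Stokes' theorem give
$$m!\,\|d\zeta\|^2=\pm\int_Mh(L^md\zeta\wedge d\zeta)=0.$$

By Stokes' theorem, $\star$ sends exact forms to forms orthogonal to all closed forms. In particular, $\star\eta$ is orthogonal to $\ker\square$. Hence there is a smooth form $\psi$ with
$$\star\eta=DD^*\psi+dd^*\psi.$$
The image of $T$ consists of exact forms by (2.5), so $DD^*\psi$ is also orthogonal to all closed forms. The same then holds for $dd^*\psi$. This form is closed, so it vanishes. Therefore $\eta=T(D^*\psi)$. ∎

In the next lemma, $C$ denotes constants depending only on $p$.

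**Lemma 4.** *Let $2k<p$. For every $\alpha\in\Omega^k$ there is $\beta\in\Omega^{k-1}$ such that*
$$\|\alpha-d\beta\|\leq CR\,\|d\alpha\|.$$
*Here $\Omega^{-1}=0$.*

*Proof.* By (2.5),
$$L^{m+1}\alpha=d\big(\gamma(u)L^m\alpha\big)-(-1)^m\gamma(u)L^md\alpha.$$
For $k\geq1$, choose $\beta$ by Lemma 3 so that $L^{m+1}d\beta$ equals the first term on the right. Then $\alpha'=\alpha-d\beta$ satisfies
$$\|L^{m+1}\alpha'\|\leq CR\,\|d\alpha\|.\tag{3.1}$$
For $k=0$, take $\alpha'=\alpha$. In this case (3.1) holds because $L^{p+1}=0$.

Since $m\geq1$, we may also write
$$L^m\alpha'=d\big(\gamma(u)L^{m-1}\alpha'\big)-(-1)^{m-1}\gamma(u)L^{m-1}d\alpha.$$
Pair this identity with $\alpha'$ and integrate the first term by parts. This gives
$$\Big|\int_MQ(\alpha')\operatorname{vol}\Big|\leq CR\,\|\alpha'\|\,\|d\alpha\|.\tag{3.2}$$
Integrating (2.6) and using (3.1) and (3.2), we obtain
$$\|\alpha'\|^2\leq CR\,\|\alpha'\|\,\|d\alpha\|+CR^2\|d\alpha\|^2.$$
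The required estimate follows. ∎

*Proof of Theorem 1.* Let $2k<p$. Lemma 4 shows that every closed $k$-form is exact. If $\alpha$ is coexact, it gives
$$\|\alpha\|\leq\|\alpha-d\beta\|\leq CR\,\|d\alpha\|.$$
Thus the eigenvalues of $\Delta$ on coexact $k$-forms are at least $(CR)^{-2}$. The eigenvalues on exact $k$-forms are those on coexact $(k-1)$-forms, so they satisfy the same bound. This proves part 1 below the middle degree. Equation (2.4) proves it above the middle degree.

Now let $2k=p$, and let $\alpha\in\Omega^k$ be closed. By (2.5), $L\alpha$ is exact. Lemma 3 therefore gives a primitive form $\alpha'$ cohomologous to $\alpha$. By Lemma 2,
$$\int_Mh(\alpha\wedge\alpha)=\pm\|\alpha'\|^2,$$
with a sign independent of $\alpha$. Hence the intersection form is definite. The dimension formula follows from part 1 by taking Euler characteristics. ∎

To apply this to groups, we use the following theorem of Seppi, Smith, and Toulisse [SST]. *If $\Gamma$ is word hyperbolic with boundary $S^{p-1}$, then every $\mathbb H^{p,q-1}$-convex cocompact representation of $\Gamma$ acts properly discontinuously and cocompactly on a smooth spacelike submanifold $\Sigma\subset\mathbb H^{p,q-1}$ diffeomorphic to $\mathbb R^p$.*

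**Theorem 2.** *Let $\Gamma$ be a torsion-free word hyperbolic group with boundary $S^{p-1}$, and let $U$ be a finite-dimensional unitary representation of $\Gamma$.*

1. *If $\rho\colon\Gamma\to\mathbf{Spin}_0(p,q)$ is $\mathbb H^{p,q-1}$-convex cocompact, then $H^k(\Gamma,S\otimes U)=0$ for $2k\neq p$.*
2. *If $p=3$ and $\rho\colon\Gamma\to\mathbf{SL}_4(\mathbb R)$ is Anosov with respect to the stabilizer of a 2-plane, then $H^k(\Gamma,\mathbb C^4\otimes U)=0$ for all $k$.*

*Proof.* The preimage of $\Sigma$ in the quadric $\langle v,v\rangle=-1$ consists of two copies of $\Sigma$. A subgroup $\Gamma'$ of index at most two preserves each copy. Then $\Gamma'\backslash\Sigma$ is a closed aspherical manifold, and the inclusion of one copy shows that $\rho|_{\Gamma'}$ is spacelike. Theorem 1 proves part 1 for $\Gamma'$. Restriction to a finite index subgroup is injective on cohomology in characteristic zero, so part 1 holds for $\Gamma$.

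For part 2, identify $\mathbf{SL}_4(\mathbb R)$ with $\mathbf{Spin}_0(3,3)$ through $\Lambda^2\mathbb R^4$. Then $\mathbb C^4$ is a half-spin representation and $\Lambda^2\rho$ is projective Anosov. By [DGK1], [DGK2], a projective Anosov representation into an orthogonal group, of a group with connected boundary, is convex cocompact in the pseudo-hyperbolic space of either the form or its negative. Both forms have signature $(3,3)$, so part 1 applies. ∎

**Remark 1.** For $p\geq3$, it follows that every affine action of $\Gamma$ with linear part $S\otimes U$ has a fixed point. This fails for the vector representation: an embedded totally geodesic hypersurface in a closed hyperbolic manifold gives a non-zero class in $H^1(\Gamma,\mathbb R^{p,1})$ [JM]. Linearity of the monodromy is also essential. A flat torus has a spacelike immersion equivariant under translations, and its cohomology is non-zero in every degree.

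## 4. The representation variety

Berger's classification [Be] contains the symmetric pairs $\big(\mathfrak g,\ \mathfrak h=\mathfrak{so}(p,q)\oplus\mathfrak k\big)$ in the following table.

| $\mathfrak g$ | $(p,q)$ with $p\geq 3$ | $\mathfrak k$ |
|---|---|---|
| $\mathfrak f_{4(4)}$ | $(4,5),\ (5,4)$ | $0$ |
| $\mathfrak e_{6(2)}$ | $(4,6),\ (6,4)$ | $\mathfrak u(1)$ |
| $\mathfrak e_{6(-14)}$ | $(8,2)$ | $\mathfrak u(1)$ |
| $\mathfrak e_{7(-5)}$ | $(4,8),\ (8,4)$ | $\mathfrak{su}(2)$ |
| $\mathfrak e_{8(8)}$ | $(8,8)$ | $0$ |
| $\mathfrak e_{8(-24)}$ | $(4,12),\ (12,4)$ | $0$ |

In each case, $(\mathfrak g/\mathfrak h)\otimes\mathbb C$ is a sum of spin or half-spin representations tensored with representations of the compact algebra $\mathfrak k$.

Let $G$ be a connected linear group with Lie algebra $\mathfrak g$, and let $H\subset G$ be the connected subgroup with Lie algebra $\mathfrak h$. Then $H$ is closed and is finitely covered by $\mathbf{Spin}_0(p,q)\times K$, with $K$ compact. For $\Gamma$ as in Theorem 2, let $\mathcal T\subset\operatorname{Hom}(\Gamma,H)$ be the set of representations whose projection to $\mathbf{PO}(p,q)$ is $\mathbb H^{p,q-1}$-convex cocompact. By [BK], $\mathcal T$ is open and closed.

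**Theorem 3.** *The set $G\cdot\mathcal T$ of conjugates of elements of $\mathcal T$ is a union of connected components of $\operatorname{Hom}(\Gamma,G)$. In particular, every continuous deformation in $G$ of an element of $\mathcal T$ is discrete, faithful, and conjugate into $H$.*

*Proof.* Let $\rho\in\mathcal T$. It is discrete and faithful, since it is convex cocompact and $\Gamma$ is torsion-free. Apply Selberg's lemma to the preimage of $\rho(\Gamma)$ in $\mathbf{Spin}_0(p,q)\times K$. This shows that $\rho$ lifts on a finite index subgroup. Theorem 2 then gives $H^1(\Gamma,\mathfrak g/\mathfrak h)=0$.

Stowe's theorem [St] says that a fixed point $x$ of a smooth action of a finitely generated group persists under small perturbations if $H^1(\Gamma,T_x)=0$. Apply it to $G/H$. Every representation near $\rho$ is then conjugate into $H$ by an element near the identity. Since $\mathcal T$ is open, so is $G\cdot\mathcal T$.

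For closedness, suppose that $\rho_n\in\mathcal T$ and $g_n\rho_ng_n^{-1}\to\rho_\infty$. The symmetric space $X_H$ embeds equivariantly and totally geodesically in $X_G$. Fix $o\in X_H$. The images under $\rho_n$ of a finite generating set move $g_n^{-1}o$ by bounded amounts. Nearest point projection to $X_H$ is $H$-equivariant and 1-Lipschitz, so they also move the projected points by bounded amounts. After conjugating in $H$ and passing to a subsequence, we may therefore assume that $\rho_n\to\rho\in\mathcal T$.

We use three facts about conjugation by real reductive groups [Ri], [RS]:

- Every orbit closure contains a unique closed orbit.
- An orbit is closed exactly when the representation has reductive Zariski closure.
- The quotient obtained by identifying representations with the same closed orbit is Hausdorff.

Choose $\rho'$ in the closed $H$-orbit contained in $\overline{H\cdot\rho}$. Then $\rho'\in\mathcal T$, and its $G$-orbit is closed. The Hausdorff property gives $\rho'\in\overline{G\cdot\rho_\infty}$. Since $G\cdot\mathcal T$ is an invariant neighborhood of $\rho'$, it contains $\rho_\infty$. ∎

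## 5. The integral homology

We now construct integral spacelike representations. Increasing the off-diagonal entries of a Gram matrix to obtain convex cocompact reflection groups is a device from [DGK1]. Here we must also keep exactly three positive directions.

**Theorem 4.** *Let $W$ be the reflection group of a compact right-angled polyhedron $P\subset\mathbb H^3$ with $n$ faces. There are a torsion-free subgroup $\Gamma\subset W$ of finite index and a faithful, Zariski dense, spacelike representation*
$$\Gamma=\pi_1(\Gamma\backslash\mathbb H^3)\longrightarrow\mathbf{Spin}_0(3,n-3)$$
*that preserves a lattice $\Lambda$ in a Clifford module $S=\Lambda\otimes\mathbb C$.*

*Proof.* Let $B$ be the Gram matrix of the outward unit normals of $P$. Its off-diagonal entries are zero for adjacent faces and less than $-1$ otherwise. It has exactly three positive eigenvalues. For an integer $N>n$, define a symmetric integer matrix $A$ by
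$$A_{ii}=1,\qquad A_{ij}=\lfloor NB_{ij}\rfloor\quad(i\neq j).$$
Then $A$ differs from $NB-(N-1)I$ by a matrix of operator norm at most $n-1$. Its fourth largest eigenvalue is therefore at most $n-N<0$. The three faces at a vertex of $P$ give a $3\times3$ identity block in $A$. Hence $A$ has signature $(3,n-3)$.

Give $\mathbb R^n$ the form $\langle f_i,f_j\rangle=A_{ij}$, where $f_i$ is the standard basis. The reflections
$$r_i(v)=v-2\langle v,f_i\rangle f_i$$
define a representation of $W$ preserving $\mathbb Z^n$. It is faithful by Vinberg's theorem [Vi]. It is irreducible because $A$ is indecomposable and non-singular. An irreducible reflection representation of a Coxeter group that is not virtually abelian, if it preserves a non-zero symmetric form, is Zariski dense in the orthogonal group of that form ([BH], [ADLM, Theorem 1.1]). This applies here.

Let $\Lambda$ be the Clifford algebra of $(\mathbb Z^n,A)$, and let $S=\Lambda\otimes\mathbb C$ with Clifford multiplication on the left. The units $f_i$ generate a linear group that is an extension of $W$ by $\{\pm1\}$. By Selberg's lemma, it has a torsion-free subgroup $\Gamma$ of finite index contained in $\mathbf{Spin}_0(3,n-3)$. This subgroup embeds in $W$ with finite index and preserves $\Lambda$.

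It remains to construct $u$. The tiling of $\mathbb H^3$ by copies of $P$ is dual to a cubulation with vertex set $W$. The union of the cubes at the identity vertex is the set of $a\in[0,1]^n$ whose support consists of pairwise adjacent faces. Choose $u_0$ with $\langle u_0,f_i\rangle=-\frac12$ for all $i$, and define
$$u(a)=u_0+\sum_ia_if_i .$$
On a cube containing the $i$-th direction, $r_i$ replaces $a_i$ by $1-a_i$. Thus $u$ extends to an equivariant map on $\mathbb H^3$.

Let $a$ and $b$ lie in cubes at the identity vertex. The indices with $a_i>b_i$ are pairwise adjacent, and so are those with $a_i<b_i$. Hence $A_{ij}(a_i-b_i)(a_j-b_j)\geq0$ for $i\ne j$, and
$$\langle u(a)-u(b),u(a)-u(b)\rangle\geq|a-b|^2=|u(a)-u(b)|^2.$$
The open stars of the vertices cover $\mathbb H^3$, so Lemma 1 applies. The resulting smooth structure is the usual one up to diffeomorphism, since the dimension is three. ∎

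The next theorem completes the proof of part 2 of the theorem in the introduction. The existence of the limit follows the arguments of [Lü] and [BV], with Theorem 1 supplying the gap. Positivity needs a separate argument, because the limit is no longer computed on a symmetric space.

**Theorem 5.** *Let $M$ be a closed hyperbolic 3-manifold with fundamental group $\Gamma$. Suppose that a spacelike representation $\Gamma\to\mathbf{Spin}_0(3,q)$ preserves a lattice $\Lambda$ in a non-zero Clifford module $S=\Lambda\otimes\mathbb C$. Then $H_*(\Gamma',\Lambda)$ is finite for every subgroup $\Gamma'$ of finite index. There is $\tau>0$ such that*
$$\lim_{i\to\infty}\frac{\log|H_1(\Gamma_i,\Lambda)|}{[\Gamma:\Gamma_i]}=\tau$$
*for every decreasing chain of finite index normal subgroups with trivial intersection.*

*Proof.* Finiteness follows from Theorem 1 and Poincaré duality. Let $M_i$ be the cover corresponding to $\Gamma_i$. Put $d_i=[\Gamma:\Gamma_i]$ and $r=\operatorname{rank}\Lambda$.

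**Step 1: a combinatorial gap.** Fix a smooth triangulation of $M$. Over each simplex, choose a basis of the local system $\Lambda$ and declare it orthonormal. Lift these choices to $M_i$.

Let $\mathcal W$ be the Whitney map defined by a smooth partition of unity on $M$, and let $\mathcal I$ be integration over simplices. These are chain maps with $\mathcal I\mathcal W=1$ [Dod]. Give forms the norm $\|(1+\Delta)^s\alpha\|$ for a fixed large integer $s$. Both maps are local and lifted from $M$, so local elliptic and Sobolev estimates bound them independently of $i$.

By Theorem 1, $d^*\Delta^{-1}$ is uniformly bounded for this norm. Thus $\mathcal K=\mathcal I\,d^*\Delta^{-1}\mathcal W$ is a uniformly bounded contraction of the simplicial cochain complex $(C^*(M_i,S),\delta)$. From $c=\delta\mathcal Kc+\mathcal K\delta c$, we get
$$\|c\|\leq\|\mathcal K\|\big(\|\delta c\|+\|\delta^*c\|\big).$$
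The combinatorial Laplacians $\Delta_{i,j}$ on $C^j(M_i,S)$ are also uniformly bounded above. Their spectra therefore lie in one compact interval of $(0,\infty)$.

**Step 2: existence of the limit.** For a rationally acyclic complex with orthonormal integral bases,
$$\sum_j(-1)^j\log|H^j(M_i,\Lambda)|=\frac12\sum_j(-1)^jj\operatorname{tr}\log\Delta_{i,j}.\tag{5.1}$$
The injectivity radius of $M_i$ tends to infinity. Hence, for each polynomial $f$, the number $d_i^{-1}\operatorname{tr}f(\Delta_{i,j})$ eventually equals the corresponding trace per fundamental domain on $\tilde M$. By Step 1, we may approximate $\log$ uniformly by polynomials on all the spectra. Thus (5.1), divided by $d_i$, converges to a number $\tau$ that does not depend on the chain.

We have $H^0(M_i,\Lambda)=0$ and $H^2(M_i,\Lambda)\cong H_1(\Gamma_i,\Lambda)$. The groups $H^3$ and $H^1$ have the same orders as the coinvariants $\Lambda_{\Gamma_i}$ and $(\Lambda^*)_{\Gamma_i}$, respectively. We show that these do not contribute to the limit.

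Fix generators of $\Gamma$, and let $D_i$ be the diameter of $\Gamma/\Gamma_i$. The group $\Gamma_i$ is generated by words of length at most $2D_i+1$. Each of the two finite coinvariant groups is therefore a quotient of $\mathbb Z^r$ by a span of vectors of norm $e^{O(D_i)}$. Choosing $r$ independent vectors among them bounds its order by $e^{O(D_i)}$.

For fixed $t$ and large $i$, the ball $B_t\subset\Gamma$ of radius $t$ injects into $\Gamma/\Gamma_i$. Packing disjoint balls along a diameter gives $D_i\leq(2t+1)d_i/|B_t|$. Since $\Gamma$ has exponential growth, $D_i=o(d_i)$. The limit in the statement therefore exists and equals $\tau$.

**Step 3: positivity.** Passing to a finite normal cover multiplies $\tau$ by the degree. By Agol's virtual fibering theorem [Ag], we may assume that $M$ fibers over $\mathbb R/\mathbb Z$ with connected fiber $F$, where $\chi(F)<0$. Let $\phi\colon\Gamma\to\mathbb Z$ be the induced homomorphism, and let $\theta$ be a closed 1-form representing it.

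Since $\tau$ does not depend on the chain, we may arrange that $\phi(\Gamma_i)=m_i\mathbb Z$ with $m_i\to\infty$. Then $M_i$ fibers over $\mathbb R/m_i\mathbb Z$ with connected fiber $F_i$, and
$$m_i|\chi(F_i)|=d_i|\chi(F)|.\tag{5.2}$$
Let $\Phi_i$ be the monodromy on $H^1(F_i,S)$.

Suppose that $\lambda$ is an eigenvalue of $\Phi_i$. By the Wang sequence, the complex $(\Omega^*(M_i,\mathcal S),\,d+z\theta\wedge)$ has non-zero cohomology for some $z\in\mathbb C$ with
$$|\operatorname{Re}z|=\frac{\big|\log|\lambda|\big|}{m_i}.$$
The imaginary part of $z$ is a unitary twist, so Theorem 1 applies to it. The real part changes $d+d^*$ by an operator of norm at most $|\operatorname{Re}z|\,\|\theta\|_\infty$. Since the resulting operator has a kernel,
$$\big|\log|\lambda|\big|\geq\epsilon\, m_i,\qquad \epsilon=\frac{\sqrt{c_3}}{R\,\|\theta\|_\infty}.\tag{5.3}$$

The integral Wang sequence embeds the cokernel of $1-\Phi_i$ on $H^1(F_i,\Lambda)$ in $H^2(M_i,\Lambda)$. This cokernel has order at least $|\det(1-\Phi_i)|$. Moreover, $|\det\Phi_i|=1$, because $\Phi_i$ is an automorphism of a lattice. By (5.3),
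$$|H_1(\Gamma_i,\Lambda)|\geq\prod_\lambda|\lambda|^{-1/2}|1-\lambda|\geq\big(2\sinh(\epsilon m_i/2)\big)^{\dim H^1(F_i,S)}.$$
Finally, $\dim H^1(F_i,S)\geq r|\chi(F_i)|$. Using (5.2) and letting $i\to\infty$, we obtain
$$\tau\geq\tfrac12\,\epsilon\, r\,|\chi(F)|>0 .\qquad∎$$

**Remark 2.** On a fibered manifold one can also obtain a spectral gap by the Witten–Novikov deformation, twisting along the fibration by a high power of a hyperbolic matrix in $\mathbf{SL}_2(\mathbb Z)$. That local system has abelian monodromy. The local systems of Theorem 4 are faithful with simple Zariski closure, and their gap is obtained without a fibration. We do not know a formula for their growth rate $\tau$.
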